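# Mixing pseudo-rotations and smooth realization on the disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $C^\infty$ area-preserving diffeomorphism of the disc that is mixing and has zero topological entropy, answering a question of Fayad and Katok. More generally, every non-atomic ergodic transformation with polylogarithmic entropy growth is isomorphic to a $C^\infty$ pseudo-rotation of the disc. We also answer a question of Herman negatively: for every Diophantine rotation number there is a $C^\infty$ pseudo-rotation that is not topologically conjugate to a rotation.

## 1. Introduction

A *pseudo-rotation* is an orientation- and area-preserving diffeomorphism of the closed unit disc whose only periodic point is the origin. Smooth pseudo-rotations have zero topological entropy, because a $C^2$ surface diffeomorphism with positive entropy has infinitely many periodic points [Ka2]. A map $f$ is *rigid* if $f^{n_k}\to\mathrm{id}$ uniformly for some $n_k\to\infty$.

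### Previous results

**Mixing.** Fayad and Katok [FK] asked whether a smooth area-preserving diffeomorphism of the disc can be mixing with zero metric entropy, or with zero topological entropy. There are Bernoulli examples of positive entropy [Ka1], and weakly mixing pseudo-rotations [AK, FS].

Herman's last geometric theorem [FKr1] excludes mixing for Diophantine rotation numbers. Bramham [Br] proved rigidity for sufficiently Liouville rotation numbers. Avila, Fayad, Le Calvez, Xu and Zhang [AFLXZ] extended this to all non-Brjuno numbers, and proved that a topologically mixing *analytic* area-preserving diffeomorphism of the disc has positive topological entropy. Non-rigid pseudo-rotations were recently found in regularity below $C^2$ [LWY, WY]. Rigidity in class $C^k$, $k\ge2$, is listed as open in [WY].

**Smooth realization.** The Anosov–Katok method realizes Liouville rotations [AK, FSW] and certain circular systems [FW] on the disc. Models of a Diophantine rotation and of an odometer are among the problems in [FK, §7]. A recent preprint [O] gives a zero-entropy system with no smooth volume-preserving model on any compact manifold, so zero entropy alone is not a sufficient hypothesis.

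**Herman's problem.** Herman [He] asked whether a $C^\infty$ pseudo-rotation with Diophantine rotation number is smoothly conjugate to a rotation. This is true near the rotations, by [FKr1] and by work of Avila and Krikorian reported in [FKr2]. Berger's non-linearizable analytic pseudo-rotations [Ber] have Liouville rotation numbers.

### New results

**Theorem A.** *There is a $C^\infty$ pseudo-rotation of the disc that is mixing of all orders and has countable Lebesgue spectrum. In particular it is topologically mixing, is not rigid, and has zero topological entropy.*

Thus the theorem of [AFLXZ] on analytic maps fails in class $C^\infty$.

Theorem A is a special case of a realization theorem. Let $T$ be an invertible measure-preserving transformation of a standard probability space $(\Omega,\mu)$. For a finite partition $\xi$ put $\xi^t=\bigvee_{i=0}^{t-1}T^{-i}\xi$, and let $H$ denote Shannon entropy. Say that $T$ has *polylogarithmic entropy growth* if there are finite partitions $\xi_1,\xi_2,\dots$ whose translates generate the σ-algebra, and constants $C_k$, such that for each $k$
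$$H(\xi_k^t)\le(\log t)^{C_k}\qquad\text{for all large }t.$$

**Theorem B.** *If $\mu$ is non-atomic and $T$ is ergodic with polylogarithmic entropy growth, then $T$ is isomorphic to a $C^\infty$ pseudo-rotation of the disc with normalized area.*

This covers all non-atomic ergodic systems with pure point spectrum, including odometers and Diophantine rotations. It also covers horocycle maps, ergodic interval exchanges and Chacon's map (see §6).

**Theorem C.** *For every Diophantine $\alpha$ there is a $C^\infty$ pseudo-rotation $f$, equal to the rotation by $\alpha$ near the origin and the boundary, with two distinct points $z,z'$ such that*
$$\liminf_{t\to\infty}t^M|f^tz-f^tz'|=0\qquad\text{for every }M.$$
*Hence $f$ is not topologically conjugate to a rotation, and $\|Df^t\|=\|Df^{-t}\|$ is not polynomially bounded. Moreover, $f$ is a $C^\infty$ limit of area-preserving conjugates of the rotation by $\alpha$.*

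The same proofs work on the annulus and the sphere. In class $C^\infty$, these theorems settle Questions 1, 3 and 4 of [AFLXZ], and Questions 6, 7, 10, 11, 13 and 15 of [FKr2].

### The method

As in [AK], our maps are limits of conjugates $G_nR_{\alpha_n}G_n^{-1}$ of rotations. However, the new conjugacy does not commute with the current rotation. It is built along a tower from factors $A^{-1}PA$, where $P$ is very close to the identity. Each factor is inserted at a level on which the *old* conjugacy is exactly $A$, up to a mild change of coordinates. The copies of $A$ then cancel. So the diffeomorphism changes only by $P$, although $A^{-1}PA$ may be far from the identity.

Short products of such factors approximate arbitrary permutations of small squares (Proposition 3.2). They also reproduce *exactly*, on many tiny rectangles, the maps $A$ needed at the next stage (Proposition 3.3). This lets the construction continue indefinitely.

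Several ingredients have precedents. Inserting and later undoing maps along a tower is the idea of the Denjoy–Rees technique [Re, BCL]. Amplifying small perturbations into shears by hyperbolic rescaling appears in Turaev's work on universality [Tu]. The manipulation of binary digits by planar maps is as in Moore [Mo].

## 2. Preliminaries

Let $\mathbb A=\mathbb R/\mathbb Z\times[-\frac12,\frac12]$, $R_\alpha(x,y)=(x+\alpha,y)$ and $S=[-\frac12,\frac12]^2$, and let $\lambda$ be area. Let $\mathcal G$ be the group of smooth area-preserving diffeomorphisms of $\mathbb R^2$ supported in the interior of $S$.

All embeddings $\iota:S\to\operatorname{int}\mathbb A$ will have constant Jacobian. For $P\in\mathcal G$, we extend $\iota P\iota^{-1}$ by the identity to an area-preserving diffeomorphism of $\mathbb A$.

The letter $C$ and the notation $O(\cdot)$ refer to absolute constants in §§2–3. Later the constants may depend on $\alpha$ in Theorem C or on $T$ in Theorem B, but never on the stage or the initial scale of the construction.

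### 2.1 Size

A smooth map $g$ has *size* at most $s\ge1$, written $s(g)\le s$, if
$$\|D^kg\|_\infty\le e^{sk^2}\qquad\text{for all }k\ge1.$$
For functions and vector fields we also require $\|g\|_\infty\le e^s$. For diffeomorphisms and embeddings we require the same derivative bounds for the inverse.

Standard cutoffs at scale $\delta$ have size $O(\log(1/\delta))$. Adding or multiplying two functions, or differentiating once, increases size by at most a bounded factor. A product of diffeomorphisms with disjoint supports has size at most the largest of their sizes. We need two further facts.

**(S1)** $s(g_1\circ\dots\circ g_N)\le2\sum s(g_i)$.

Indeed, Faà di Bruno's formula has at most $k^k\le e^{k^2}$ terms, so $s(g\circ h)\le s(g)+s(h)+1$.

**(S2)** If a compactly supported vector field $Z$ has size at most $s$ and $\|DZ\|\le1$, then its time-one map has size at most $6s$.

To see this, let $M_k$ be the supremum of the $k$-th derivative of the flow over $|t|\le1$. Then $M_1\le e$, and Gronwall's inequality gives
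$$M_k\le e\sum_{j=2}^kj^ke^{sj^2}\max_{k_1+\dots+k_j=k}M_{k_1}\cdots M_{k_j}.$$
Since $k^2-\sum k_i^2\ge kj/2$, induction yields $M_k\le e^{6sk^2}\sum_{j\ge2}e^{1-kj}\le e^{6sk^2}$.

Call a diffeomorphism $P$ *$a$-small* if $s(P)=O(a)$ and $\|P-\mathrm{id}\|_\infty\le e^{-a^2+O(a)}$. This property survives inversion, and conjugation by a map of size $O(a)$. Each small map below is conjugated only a bounded number of times, so the implied constants stay bounded. Interpolation between $C^0$ and $C^{2k}$ shows that an $a$-small map satisfies
$$\|P-\mathrm{id}\|_{C^k}\le C_ke^{-a},\tag{2.1}$$
with $C_k$ independent of $a$.

### 2.2 Limits

**Lemma 2.1.** *Let $G_n$ be area-preserving diffeomorphisms of $\mathbb A$, each equal to the identity near the boundary. Let $\alpha_n\to\alpha\notin\mathbb Q$ and $f_n=G_nR_{\alpha_n}G_n^{-1}$. Suppose that $\sum_n\|f_{n+1}f_n^{-1}-\mathrm{id}\|_{C^k}<\infty$ for every $k$. Then $f_n$ converges in $C^\infty$ to a diffeomorphism $f$. Through the map $(x,y)\mapsto\sqrt{y+1/2}\,e^{2\pi ix}$, this limit induces a $C^\infty$ pseudo-rotation with rotation number $\alpha$.*

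*Proof.* Induction on $k$ and the chain rule show that $\|f_n\|_{C^k}$ is bounded. Hence $(f_n)$ is Cauchy in every $C^k$. The limit has Jacobian one and the same infinite jet as $R_\alpha$ along the boundary. It is therefore a diffeomorphism, and the induced disc map is smooth at the origin.

To exclude periodic points we use Hopf's chord theorem [Ho]: if a planar continuum has no horizontal chord of length $u>0$ and none of length $v>0$, then it has none of length $u+v$.

Lift all maps to the strip, so that $\tilde f_n=\tilde G_n\tilde R_{\alpha_n}\tilde G_n^{-1}\to\tilde f$. Suppose $\tilde f^kz=z+(l,0)$. Then $z$ is an interior point. Assume $l/k<\alpha$, the other case being symmetric. Choose $l/k<p/q<\alpha$, and put $g=\tilde f^q-(p,0)$ and $j=pk-ql\ge1$. Then $g^kz+(j,0)=z$, so $gz\ne z$.

Take a closed disc $\Delta$ about $z$ disjoint from $g\Delta$ and from $\Delta+(1,0)$. For large $n$, the map $g_n=\tilde f_n^q-(p,0)$ satisfies $g_n\Delta\cap\Delta=\emptyset$ and $g_n^kz+(j,0)\in\Delta$. So $\tilde G_n^{-1}\Delta$ has no horizontal chord of length $1$ or $q\alpha_n-p>0$, but has one of length $k(q\alpha_n-p)+j$. This contradicts Hopf's theorem. ∎

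### 2.3 Conjugating along a tower

**Lemma 2.2.** *Let $g$ be an area-preserving diffeomorphism of $\mathbb A$ and $I$ a finite interval of integers. Suppose the embeddings $\iota_t=g^t\iota$, $t\in I$, have disjoint images. Given $\sigma_t\in\mathcal G$, put $V_t=\sigma_t\sigma_{t-1}\cdots\sigma_{\min I}$, and assume $V_{\max I}=\mathrm{id}$. Set*
$$u=\prod_{t\in I}\iota_tV_t\iota_t^{-1},\qquad\Pi=\prod_{t\in I}\iota_t\sigma_t\iota_t^{-1}.$$
*Then $ugu^{-1}=\Pi g$.*

*Suppose also that $G$ is an area-preserving diffeomorphism and that, whenever $\sigma_t\ne\mathrm{id}$, we have $\sigma_t=A_t^{-1}P_tA_t$ and $G\iota_t=\kappa_tA_t$ with $A_t,P_t\in\mathcal G$. Then*
$$G\Pi G^{-1}=\prod_{\sigma_t\neq\mathrm{id}}\kappa_tP_t\kappa_t^{-1},\tag{2.2}$$
*and the factors have disjoint supports.*

*Proof.* On $\iota_t(S)$, the map $gu^{-1}g^{-1}$ equals $\iota_tV_{t-1}^{-1}\iota_t^{-1}$, where $V_{\min I-1}=\mathrm{id}$. Elsewhere it is the identity. Multiplying by $u$ gives the first claim, and substitution gives the second. ∎

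The maps $A_t$ do not appear on the right of (2.2). All our convergence estimates rest on this cancellation.

We will use one special case repeatedly. Suppose $F=F_1\cdots F_K$, $I=[-KQ,KQ]$, and
$$\sigma_{-jQ}=F_j,\qquad\sigma_{jQ}=F_j^{-1}\qquad(1\le j\le K),$$
with all other $\sigma_t$ trivial. Then $V_t=F$ for $-Q\le t<Q$, and $V_{KQ}=\mathrm{id}$. We call this *inserting $F$ along $(g,\iota)$ with step $Q$*.

## 3. Two factorization results

Write
$$X_\psi(x,y)=(x+\psi(y),y),\qquad Y_\phi(x,y)=(x,y+\phi(x)),\qquad\Lambda=\operatorname{diag}(2,\tfrac12).$$
The commutator $[g,h]=ghg^{-1}h^{-1}$ is supported in $Z\cup gZ\cup hZ$, where $Z=\operatorname{supp}g\cap\operatorname{supp}h$. In particular, $[Y_\phi,X_\psi]$ has compact support if $\phi$ and $\psi$ do.

A map has *cost* at most $N\ge3$ if it is a product of at most $N$ maps $[Y_\phi,X_\psi]^{\pm1}\in\mathcal G$, where $\phi,\psi$ are supported in $[-\frac12,\frac12]$, bounded by $1$, and of size at most $\log N$. Such a map has size $O(N\log N)$.

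Describe almost every point of $S$ by binary digits:
$$x+\tfrac12=0.z_1z_2\dots,\qquad y+\tfrac12=0.z_0z_{-1}\dots.$$
Let $\beta$ be the baker's map, which is the left shift of $(z_j)$. Let $\tau$ exchange $z_0$ and $z_1$.

**Lemma 3.1.**

(a) *There are $L\in\mathcal G$ of finite cost and $0<c\le\frac18$ such that $L^{\pm1}=\Lambda^{\pm1}$ on $[-c,c]^2$.*

(b) *For $0<\varepsilon\le\frac12$, each of $\beta$ and $\tau$ agrees, off a set of area $\varepsilon$, with a map of cost at most $\varepsilon^{-C}$.*

*Proof.* (a) Commutators of linear vertical and horizontal shears generate a non-central normal subgroup of $SL_2(\mathbb R)$, hence the whole group. Write $\Lambda$ as a product of such commutators and their inverses. Cut off the linear functions away from $0$, and conjugate by a small homothety.

(b) An *$N$-cell* is a cell of the $N\times N$ grid in $S$. Permutations of cells act by translations. We first claim that every permutation of $N$-cells agrees, off area $\delta$, with a map of cost $(N/\delta)^C$.

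Shift one infinite column, and one infinite row, by one cell. The commutator of these discontinuous shears is a 3-cycle on an L-shaped triple of cells, and every such triple arises this way. Smooth the two step functions at scale $\delta'$, keeping their supports inside the original intervals and their values between $0$ and $\pm1/N$. The new commutator is supported in the interior of the union of the three cells. It differs from the 3-cycle on area $O(\delta')$.

These 3-cycles generate the alternating group of the cells. For $N\ge3$ this group acts transitively by conjugation on its 3-cycles, of which there are fewer than $N^6$. So every 3-cycle is a word of length $O(N^6)$ in the generators, and every even permutation is a word of length $O(N^8)$. Every permutation of $N$-cells is an even permutation of $2N$-cells. Errors add under composition of measure-preserving maps, so the claim follows. It covers $\tau$.

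For $\beta$, take $N$ large and even, and let $Z=[0,1/N]^2$. A homothetic copy $L_N$ of $L$ equals $\Lambda$ on $Z$, has cost $N^C$, and is supported in a square $Z'\supset Z\cup\Lambda Z$ of side $O(1/N)$. For each $N$-cell $Q$ disjoint from $Z'$, perform three operations:

1. exchange $Q$ and $Z$;
2. apply $L_N$;
3. exchange the four $2N$-cells of $\Lambda Z$ with those of $Q$.

The composite is supported in $Q\cup Z'$. It maps the four vertical quarters of $Q$ onto the four $2N$-cells of $Q$, by $\Lambda$ followed by translations. The map $\beta$ also takes each such quarter to a $2N$-cell by $\Lambda$ and a translation.

After treating all $Q$ and applying one more permutation of $2N$-cells, we therefore obtain $\beta$ off area $O(N^{-2})$. We used $O(N^2)$ permutations and copies of $L_N$. Take $N$ to be a large constant times $1/\varepsilon$, and apply the claim with $\delta=N^{-4}$. ∎

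Fix $L$ and $c$ from now on.

**Proposition 3.2 (approximation).** *Let $b$ be a large integer and $\pi$ a permutation of the dyadic squares of side $2^{-b}$ in $S$. There is a product*
$$W=(A_{4b}^{-1}P_{4b}A_{4b})\cdots(A_1^{-1}P_1A_1),$$
*with each $A_i$ of cost at most $b^C$ and each $P_i\in\mathcal G$ $b$-small, with the following property. Off a set of area $1/b$, every point of a dyadic square $Q$ is mapped by $W$ into $\pi(Q)$.*

*Proof.* The square containing a point is specified by the $2b$ *visible* digits $z_j$, $-b<j\le b$.

By Beneš's factorization [Ben], every permutation of $\{0,1\}^n$ is a product of $2n-1$ permutations that each change only one coordinate. To recall the proof, forget the last coordinate of source and target. This turns the permutation into a 2-regular bipartite multigraph. A proper 2-colouring of its edges factors the permutation as $\pi_1\pi_2\pi_3$, where $\pi_1,\pi_3$ change only the last coordinate and $\pi_2$ preserves it. Induct on both halves simultaneously.

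It therefore suffices to realize the following operation by one factor $A^{-1}PA$, with error $O(b^{-4})$: flip one visible digit when the other $2b-1$ lie in a prescribed set.

Put $m=2b^2$. Let $A^*$ be a permutation of the digit positions in $[-m,m]$ that sends the $2b-1$ controlling digits to positions $1,\dots,2b-1$, and the digit to be flipped to position $-m$. Adjacent transpositions have the form $\beta^{-j}\tau\beta^j$, so $A^*$ is a word of length $O(m^3)$ in $\beta^{\pm1}$ and $\tau$. By Lemma 3.1(b) with $\varepsilon=b^{-10}$, it agrees off area $O(b^{-4})$ with a map $A$ of cost $b^C$.

After $A^*$, the control condition reads $x\in J$, where $J$ is a union of dyadic intervals of length $2^{1-2b}$. Let
$$P^*(x,y)=\big(x,\ y+2^{-m-1}\mathbf 1_J(x)\bmod1\big).$$
This flips digit $-m$ exactly when $x\in J$. Carries affect only the positions $-m<j\le0$, which hold no originally visible digit. Thus $(A^*)^{-1}P^*A^*$ acts correctly on the visible digits.

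In each dyadic column over $J$, multiply the Hamiltonian of this vertical translation by a cutoff supported in the interior of the column. Choose the cutoff equal to $1$ outside margins of relative width $b^{-4}$. Its size is $O(b)$. By (S2), the resulting time-one map $P$ is $b$-small. It equals $P^*$ off area $O(b^{-4})$. ∎

**Proposition 3.3 (exact replication).** *Let $a$ be a large integer and $m=a^2$. Suppose*
$$1\le K\le e^a,\quad 3\le N\le e^a,\quad10\le d\le e^a,\quad\ell_1,\ell_2\ge e^{-N},\quad\max(Kd\ell_1,\ell_2)\le e^{-m}.$$
*Put $\rho_j(x,y)=(\ell_1(x+dj),\ell_2y)$. Let $A_j$, $|j|\le K$, be maps of cost at most $N$ that take at most $N$ distinct values. Then there is a product $F$ of $O(N^3)$ maps $L^{\mp m}PL^{\pm m}$, with each $P\in\mathcal G$ $a$-small, such that*
$$F\rho_j=\rho_jA_j\quad\text{on }S\qquad(|j|\le K).$$

*Proof.* **Shears on a small square.** Let $\delta=c2^{-m}$ and $\Sigma=[-\delta,\delta]^2$. Then $L^{\pm m}=\Lambda^{\pm m}$ on $\Sigma$. Call a vertical or horizontal shear *admissible* if its function is $\delta\varphi(\cdot/\delta)$, where $\varphi$ has size $O(a)$ on $[-2,2]$. For an admissible vertical shear $Y$,
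$$\Lambda^mY\Lambda^{-m}(x,y)=(x,\ y+c4^{-m}\varphi(x/c)).$$
Multiply the Hamiltonian of this shear, normalized to vanish at $0$, by a fixed cutoff supported in $[-2c,2c]^2$ and equal to $1$ near $[-c,c]^2$. The time-one map $P$ is $a$-small, and
$$L^{-m}PL^mz=Yz\qquad\text{whenever }z,Yz\in\Sigma.$$
Horizontal shears are obtained in the same way from $L^mPL^{-m}$. So it suffices to use $O(N^3)$ admissible shears, provided the relevant points stay in $\Sigma$.

**Rescaling.** Write $\Lambda$ as a product of four linear shears; these are admissible. Fix $c_1>0$ so that all partial products for $\Lambda^{\pm1}$ map $c_1\Sigma$ into $\Sigma$. Let
$$Z=[-(K+1)d,(K+1)d]\times[-3,3].$$
For large $a$ we have $\rho_0Z\subset c_1\Sigma$.

Let $i\ge0$ be maximal with $\Lambda^i\rho_0Z\subset c_1\Sigma$. Then $i=O(N)$ and $2^i\ell_1\asymp\delta/(Kd)$. If $s(\Phi)\le a$, the shear $\Lambda^i\rho_0Y_\Phi\rho_0^{-1}\Lambda^{-i}$ is admissible, since its function is $2^{-i}\ell_2\Phi(x/(2^i\ell_1))$. Hence $\rho_0Y_\Phi\rho_0^{-1}$ is a product of $O(N)$ admissible shears. If $z,Y_\Phi z\in Z$, all intermediate images of $\rho_0z$ lie in $\Sigma$. The same holds for $\rho_0X_\psi\rho_0^{-1}$, using negative powers of $\Lambda$.

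**Acting on many squares at once.** Let $[Y_\phi,X_\psi]^{\pm1}$ be one of the commutators in a factorization of some $A_j$. For a set $J$ of indices in $[-K,K]$, put $\Phi=\sum_{j\in J}\phi(\cdot-dj)$. Then $s(\Phi)\le a$.

Under the four shears of $[Y_\Phi,X_\psi]^{\pm1}$, a point of $S+(dj,0)$ moves by at most $2$ in each coordinate. It stays in $Z$ and meets no translate of $\phi$ except the $j$-th. So this map acts on $S+(dj,0)$ as the translate of $[Y_\phi,X_\psi]^{\pm1}$ if $j\in J$, and as the identity otherwise.

For each of the at most $N$ values $A$, take $J=\{j:A_j=A\}$ and apply this to each of the at most $N$ commutators of $A$. The total is $O(N^3)$ admissible shears. ∎

The number of factors does not depend on $K$. A short word can therefore create many copies of a map, for use in a much longer word at the next stage.

### Scales

Put $a'=\lceil\exp((\log a)^2)\rceil$, and write $a''=(a')'$ and $a'''=(a'')'$. Starting from a large integer $a_{-1}$, define
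$$a_{n+1}=a_n''',\qquad m_n=a_n^2,\qquad K_n=a_{n+2}.$$
For any fixed $C$, once $a_{-1}$ is large enough,
$$a^C\le a'\quad(a\ge a_{-1}),\qquad a_{n+4}^C\le e^{a_n}\quad(n\ge-1).\tag{3.1}$$
All comparisons of scales below follow from (3.1).

## 4. Proof of Theorem C

Let $R=R_\alpha$, and let $\|t\alpha\|$ denote distance to $\mathbb Z$.

**Towers.** For $n\ge0$ there is a continued-fraction denominator $Q_n\ge e^{a'_{n-1}}$, with $\log Q_n=O(a'_{n-1})$, such that
$$\|t\alpha\|\ge\|Q_n\alpha\|/(8K_n^2)\qquad(0<t\le2K_nQ_n).$$
Indeed, let $q$ be the first denominator that is at least $e^{a'_{n-1}}$. The Diophantine condition gives $\log q=O(a'_{n-1})$. Let $q_1\le2K_nq<q_2$ be consecutive denominators. If $q_2>2K_nq_1$, take $Q_n=q_1$. Otherwise take $Q_n=q$, and use $\|t\alpha\|>1/(2q_2)\ge1/(8K_n^2q)$.

Put $d_n=10K_n^2$, $w_n=\|Q_n\alpha\|/d_n$ and $\iota_n(z)=w_nz$. The squares $R^t\iota_n(S)$, $|t|\le K_nQ_n$, are disjoint. By the Diophantine condition again,
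$$a'_{n-1}\le\log(1/w_n)=O(a'_{n-1}).$$

Choose points $z_n=(x_nw_n,0)$ with $x_n\in(c/2,c]$, such that $z_{n+1}=2^{-k_n}z_n$ for positive integers $k_n$. Then $k_n=O(a_n')$. Define
$$A_{n,0}=L^{k_n},\qquad A_{n,j}=L^{(-1)^jm_n}\quad(0<|j|\le K_n).$$

**Conjugacies.** We construct $u_n$ such that
$$u_nR^{jQ_n}\iota_n=R^{jQ_n}\iota_nA_{n,j}\qquad(|j|\le K_n).\tag{4.1}$$
For $n=0$, take (4.1) as the definition and extend by the identity.

Let $n\ge1$. Then $R^{jQ_n}\iota_n=\iota_{n-1}\rho_{\pm j}$, with $\ell_1=\ell_2=w_n/w_{n-1}$ and $d=d_n$. The sign is immaterial because $A_{n,j}=A_{n,-j}$. Apply Proposition 3.3 to the maps $A_{n,j}$, with $a=a_{n-1}$, $K=K_n$ and $N=Ca_n'$.

The resulting word $F$ has at most $K_{n-1}/2$ factors. After padding with identity factors, we can write
$$F=F_1\cdots F_{K_{n-1}},\qquad F_j=A_{n-1,j}^{-1}P_jA_{n-1,j},$$
with each $P_j$ $a_{n-1}$-small. Let $u_n$ be obtained by inserting $F$ along $(R,\iota_{n-1})$ with step $Q_{n-1}$. Then $u_n\iota_{n-1}=\iota_{n-1}F$, which gives (4.1).

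Counting only nontrivial factors, (S1) gives $s(u_n)\le(a_n')^C$. Thus $G_n=u_0\cdots u_{n-1}$, with $G_0=\mathrm{id}$, has size at most $a_n$.

**Convergence.** Put $f_n=G_nRG_n^{-1}$. By (4.1) at stage $n-1$,
$$G_nR^{jQ_{n-1}}\iota_{n-1}=\kappa_jA_{n-1,j},\qquad\kappa_j=G_{n-1}R^{jQ_{n-1}}\iota_{n-1}.$$
Here $s(\kappa_j)=O(a_{n-1})$. By (2.2), $f_{n+1}f_n^{-1}$ is $a_{n-1}$-small for $n\ge1$. So (2.1) and Lemma 2.1 give a limit $f$ that induces a smooth pseudo-rotation. All the $G_n$ are the identity on $\{|y|\ge\frac14\}$. Hence $f=R$ there, and the convergence is also $C^\infty$ on the disc.

**The two orbits.** By (4.1) with $j=0$, we have $u_n(0)=0$ and $u_n(z_{n+1})=z_n$. So $G_n(0)=0$ and $G_n(z_n)=z_0$.

For $0\le t<Q_{n-1}$ we have $u_nR^t=R^tu_n$ on $\iota_{n-1}(S)$. Thus $f_{n+1}^t$ and $f_n^t$ agree at $0$ and at $z_0$ for these $t$.

Now take $t=K_nQ_n<Q_{n+1}$. The map $u_{n+1}$ is the identity on $R^t\iota_n(S)$, so
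$$f^tz_0=f_{n+2}^tz_0=G_{n+1}R^tz_{n+2},\qquad f^t0=G_{n+1}R^t0.$$
The distance between these points is at most $e^{a_{n+1}}w_{n+2}\le e^{a_{n+1}-a'_{n+1}}$, whereas $\log t=O(a'_{n-1})$. This proves Theorem C. ∎

## 5. Proof of Theorem B

Taking joins, assume that the $\xi_k$ increase, and let $\xi_0$ be trivial. The atom of $\xi^t$ containing $\omega$ is its *$\xi$-name of length $t$*.

Put $p_{-1}=0$ and $q_{-1}=1$. Choose integers recursively so that
$$p_{n+1}q_n-p_nq_{n+1}=1,\qquad e^{a_n'}\le q_{n+1}\le2e^{a_n'}.$$
The numbers $\alpha_n=p_n/q_n$ converge to a Liouville number, and
$$\alpha_{n+1}=\alpha_n+\frac1{q_nq_{n+1}},\qquad q_{n-1}\alpha_n\equiv\frac1{q_n}\pmod1.$$
For $n\ge0$ define
$$\gamma_n=\frac1{a_{n-1}},\qquad e_n(x,y)=(1-\gamma_n)\Big(\frac x{q_n},y\Big),\qquad e_{n,t}=R_{\alpha_n}^te_n,\qquad t_{n,j}=10jq_{n-1}.$$
The rectangles $e_{n,t}(S)$, $t\bmod q_n$, are disjoint and cover area $1-O(\gamma_n)$. Also
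$$e_{n,t_{n,j}}=R_{10j/q_n}e_n,\qquad t_{n,2K_n}\le\gamma_{n+1}q_n.$$

### 5.1 Rokhlin towers of low complexity

**Lemma 5.1.** *There are $C$ and $t_0$ with the following property. For every $h$ there is a set $E$ of positive measure whose return times are all at least $h$, and such that $H(\{E,E^c\}^t)\le(\log t)^C$ for all $t\ge t_0$.*

*Proof.* If every $\xi_k$-process is periodic, the periods are unbounded, since $\mu$ is non-atomic. Let $E$ be an atom of a periodic factor of period at least $h$. It has at most $t+1$ names of length $t$.

Otherwise fix a non-periodic process $\xi=\xi_k$. By ergodicity there is a non-periodic name $w_1w_2\dots$ all of whose prefixes have positive measure. The least period $p(l)$ of the prefix of length $l$ is nondecreasing and unbounded.

Suppose $p=p(l-1)<p'=p(l)$. Then $p+p'\ge l$, since otherwise $w_l=w_{l-p'}=w_{l-p'-p}=w_{l-p}$. So $p(l)>l/2$ for arbitrarily large $l$.

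Let $E$ be the cylinder of such a prefix. Its return times exceed $l/2$. For $t\le l/2$ it has at most $t+1$ names of length $t$. For $t>l/2$, the partition $\xi^{3t}$ refines $\{E,E^c\}^t$. ∎

Choose such a set $E_n$ with $h=q_{n+2}$, so that $\mu(E_n)\le1/q_{n+2}$. Put
$$r_n(\omega)=\min\{t\ge0:T^{-t}\omega\in E_n\},$$
$$B_n=\{\omega:\ q_n\mid r_n(\omega)\ \text{ and }\ T^t\omega\notin E_n\text{ for }0<t<q_n\}.$$
The levels $T^tB_n$, $0\le t<q_n$, are disjoint and omit measure at most $q_n/q_{n+2}$. Let $\mu_n$ be normalized measure on $B_n$.

Let $N_n=8^{m_n}q_n$, and let $\zeta_n$ be the partition by the values of $\mathbf 1_{E_n}$ and $r_n\bmod N_n$. Choose a nondecreasing sequence $k(n)\to\infty$ so slowly that $H(\xi_{k(n)}^{2q_{n+1}})\le(a_n'')^{1/4}$ for all $n$. Put
$$\eta_n=\xi_{k(n)}\vee\zeta_0\vee\dots\vee\zeta_n,$$
and let $\eta_{-1}$ be trivial. A $\zeta_j$-name is determined by the initial residue and the visits to $E_j$. Lemma 5.1 and (3.1) therefore give
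$$H(\eta_n^{2q_{n+1}})\le(a_n'')^{1/3}.\tag{5.1}$$

**Lemma 5.2.** *For $n\ge0$ there are a measure-preserving map $\psi_n:(B_n,\mu_n)\to(S,\lambda)$ and a partition of $S$ into at most $\exp\sqrt{a''_{n-1}}$ horizontal bands, with these properties.*

(i) *One band, possibly empty and of area at most $\gamma_n$, is called exceptional. On the preimage of each other band, the $\eta_{n-1}$-name of length $q_n$ is constant. For $n\ge1$, these other bands are arranged in increasing order of $r_{n-1}\bmod q_{n-1}$.*

(ii) *Let $\square_n(\omega)$ be the dyadic square of side $2^{-m_n}$ containing $\psi_n(\omega)$. Off a set of $\mu_n$-measure $\gamma_n$, it is a function of the $\eta_n$-name of $\omega$ of length $q_n$.*

*Proof.* By (5.1) and Markov's inequality, some list of at most $\exp(2(a''_{n-1})^{1/3}/\gamma_n)$ atoms of $\eta_{n-1}^{2q_n}$ covers measure $1-\gamma_n/2$. Call a word of length $q_n$ *common* if it is a subword of a listed name. There are fewer than $\exp\sqrt{a''_{n-1}}-1$ common words.

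If $\omega\in B_n$ has an uncommon name, then the points $T^{-t}\omega$, $0\le t<q_n$, all lie in unlisted atoms. Such $\omega$ therefore have $\mu_n$-measure at most $\gamma_n$.

Divide $B_n$ into one class for each common name, and one exceptional class. Assign to the classes bands of the same measures, in the required order.

Cut each class into pieces according to $r_n\bmod N_n$. Each residue has $\mu$-measure at most $1/N_n+\mu(E_n)\le2/N_n$. So each piece has $\mu_n$-measure at most $4\cdot8^{-m_n}$.

Identify a class, measure-preservingly, with an interval in which its pieces are consecutive subintervals. Identify its band with the same interval, so that its intersections with the dyadic squares are consecutive subintervals. This defines $\psi_n$.

In each class, at most $4^{m_n}$ pieces are split between different squares. The split pieces have total measure at most $4e^{a_n}2^{-m_n}\le\gamma_n$. This proves (ii). ∎

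Define $\Psi_n:\Omega\to\mathbb A$ by
$$\Psi_n(T^t\omega)=e_{n,t}\psi_n(\omega)\qquad(\omega\in B_n,\ 0\le t<q_n),$$
and let it be constant off the tower. Then $(\Psi_n)_*\mu$ is within $O(\gamma_n)$ of $\lambda$ in total variation. Also $\Psi_nT=R_{\alpha_n}\Psi_n$ off measure $O(\gamma_n)$. We call the images of the bands under the maps $e_{n,t}$ the *$n$-boxes*.

### 5.2 Matching consecutive towers

In this subsection $n$ is fixed and often omitted. Thus $a=a_n$, $q=q_n$, $\gamma=\gamma_n$, $e_t=e_{n,t}$ and $R=R_{\alpha_n}$. We write $\bar q=q_{n+1}$. Let $I_n$ be the integer interval $[-t_{n,K_n},\,q-t_{n,K_n})$.

**Lemma 5.3.** *There is an area-preserving diffeomorphism $h_n$ of $\mathbb A$, equal to the identity near the boundary and of size at most $a^C$, such that the following hold with $g_n=h_nR_{\alpha_{n+1}}h_n^{-1}$.*

(H1) *The $C^0$ distance between $g_n^t$ and $R^t$ is at most $e^{a^C-a'}$ for $|t|\le q$.*

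(H2) *$g_n^te_0=e_t$ for $t\in I_n$.*

(H3) *$h_ne_{n+1,t_{n+1,j}}=e_0\rho_j$ for $|j|\le2K_{n+1}$. Here $\rho_j$ is as in Proposition 3.3, with*
$$d=\frac{10}{1-\gamma_{n+1}},\qquad\ell_1\asymp4^{m_n}\frac q{\bar q},\qquad\ell_2\asymp4^{-m_n}.$$

(H4) *There are $B_n'\subset B_n$ with $\mu_n(B_n')=1-O(\gamma)$ and a map $\tilde\psi_n:B_n'\to S$ such that*
$$h_n\Psi_{n+1}(T^t\omega)=e_t\tilde\psi_n(\omega)\qquad(\omega\in B_n',\ t\in I_n,\ t\ge0).$$
*Each point of $B_n'$ lies below level $\bar q-q$ of the $(n+1)$-st tower, over a non-exceptional band.*

*Proof.* We compose a squeeze, a twist and a small correction.

**The squeeze.** Let $\chi$ be a cutoff supported in $(-\frac12,\frac12)$ and equal to $1$ on $|x|\le(1-\gamma_{n+1})/2$. Since $\gamma_{n+1}=1/a$, the Hamiltonian $xy\chi(x)\chi(y)$ has size $O(\log a)$. Its flow for time $m_n\log4$ has size at most $a^C$, as one sees by subdividing the time interval and using (S1) and (S2).

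Conjugate this map by $(x,y)\mapsto(\gamma x/q,y)$ and repeat it with period $1/q$. We obtain a map $v_0$ that commutes with $R$ and is supported where $\operatorname{dist}(x,\mathbb Z/q)\le\gamma/q$. It equals $\Lambda^{2m_n}$ on the rectangle
$$|x|\le4^{-m_n-1}\gamma/q,\qquad|y|\le(1-\gamma_{n+1})/2.$$

**The twist.** Suppose $\omega\in B_{n+1}$ lies over a non-exceptional band. By Lemma 5.2(i), the residue $r_n(\omega)\bmod q$ is a step function $l(y)$ of the height $y$ of $\Psi_{n+1}(\omega)$, with at most $q$ steps.

Choose a smooth function $\vartheta$ of size $O(a)$, vanishing for $|y|\le\gamma$ and for $|y|\ge\frac12-\gamma$, such that
$$\vartheta(y)\equiv l(y)\alpha_n-\frac1{2q}\pmod1\tag{5.2}$$
off a set of length $O(\gamma)$. The map $v=X_\vartheta v_0$ commutes with $R$ and has size at most $a^C$.

**The correction.** Let $\mathcal H=y\circ v^{-1}$, with Hamiltonian flow $\varphi^s=vR_sv^{-1}$. Then
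$$vR_{\alpha_{n+1}}^tv^{-1}=\varphi^{t/(q\bar q)}R^t.$$
For $t\in I_n$, take cutoffs $\chi_t$ of size $O(a)$, with disjoint supports in the interior of $\mathbb A$, equal to $1$ on the $\gamma/(8q)$-neighbourhood of $e_t(S)$. Let $w$ be the time-one map of the Hamiltonian
$$-\sum_{t\in I_n}\frac t{q\bar q}\chi_t\mathcal H.$$
It has size at most $a^C$. Both $w$ and the maps $\varphi^s$, $|s|\le1/\bar q$, move points by at most $e^{a^C}/\bar q$. Hence $w\varphi^{t/(q\bar q)}=\mathrm{id}$ on $e_t(S)$. In particular, $w=\mathrm{id}$ on $e_0(S)$.

Put $h_n=wv$. Then (H1) and (H2) hold. On the rectangles in (H3) we have $v_0=\Lambda^{2m_n}$, and both $X_\vartheta$ and $w$ fix their images pointwise. This gives (H3).

**Proof of (H4).** Let $B_n'$ consist of the points $\omega=T^s\omega'\in B_n$, with $\omega'\in B_{n+1}$, such that:

- $2\gamma<s/\bar q<1-2\gamma$;
- the column $\{T^i\omega':0\le i<\bar q\}$ avoids $E_n$;
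- $\omega'$ lies over a non-exceptional band, and (5.2) holds at its height $y$.

The complement of the tower and the columns meeting $E_n$ have total measure $O(q_{n+1}/q_{n+2})$, far less than $\gamma/q$. Visits to $B_n$ are at least $q$ apart, so the remaining conditions exclude $\mu_n$-measure $O(\gamma)$.

For $\omega\in B_n'$ we have $s+l(y)\equiv0\pmod q$. The first coordinate of $\Psi_{n+1}(\omega)$ is
$$s\alpha_n+\frac s{q\bar q}+O(1/\bar q),$$
so this point lies outside the support of $v_0$. By (5.2), its image under $v$ has first coordinate $(s/\bar q-\frac12)/q+O(1/\bar q)$. Also, (5.2) forces $\vartheta(y)\neq0$, so $|y|<\frac12-\gamma$. The image therefore lies in $e_0(S)$.

Define $\tilde\psi_n=e_0^{-1}h_n\Psi_{n+1}$ on $B_n'$. Since $s+q<\bar q$, (H2) gives the formula in (H4). ∎

**Lemma 5.4.** *There is a word $W_n$ as in Proposition 3.2, with $b=a_n''$, such that*
$$W_n\tilde\psi_n(\omega)\in\square_n(\omega)$$
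*off a set of $\mu_n$-measure $O(\gamma_n)$.*

*Proof.* On the $(n+1)$-st tower, $h_n\Psi_{n+1}$ pushes $\mu$ to a measure of density at most $1+O(\gamma)$. So $\tilde\psi_n$ pushes $\mu_n|_{B_n'}$ to a measure of density at most $1+O(\gamma)$ and mass $1-O(\gamma)$. This measure is within $O(\gamma)$ of $\lambda$ in total variation.

Call dyadic squares of side $2^{-b}$ *fine*, and those of side $2^{-m_n}$ *coarse*. The fine square containing $\tilde\psi_n(\omega)$ determines $\Psi_{n+1}(\omega)$ up to distance $\varepsilon=2^{1-b}e^{a^C}$.

There are at most $\bar qe^{\sqrt b}$ boxes of stage $n+1$. The $\varepsilon$-neighbourhood of their boundaries has area far less than $\gamma/q$. Discard the points whose $\Psi_{n+1}$-image lies in this neighbourhood.

For the remaining points, the fine square determines the level and band of $\omega$ in the $(n+1)$-st tower. By (H4) and Lemma 5.2(i), it determines the $\eta_n$-name of $\omega$ of length $q$. By Lemma 5.2(ii), there is therefore a map $\Gamma$ from fine squares to coarse squares such that
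$$\square_n(\omega)=\Gamma\big(\text{fine square containing }\tilde\psi_n(\omega)\big)$$
off $\mu_n$-measure $O(\gamma)$.

The square $\square_n$ is uniformly distributed. So we may change $\Gamma$ on a fraction $O(\gamma)$ of the fine squares to give every coarse square the same number of preimages. There is then a permutation $\pi$ of the fine squares with $\pi(Q)\subset\Gamma(Q)$ for every $Q$. Apply Proposition 3.2 to $\pi$. ∎

### 5.3 The diffeomorphisms

Let $A_i,P_i$, $1\le i\le4a_n''$, be the maps in the word $W_n$. For $|j|\le2K_n$ define
$$A_{n,j}=\begin{cases}L^{(-1)^jm_n},&|j|\le K_n,\\A_i,&|j|=K_n+i,\quad1\le i\le4a_n'',\\\mathrm{id},&\text{otherwise.}\end{cases}$$
The second group will be used to carry out $W_n$. The first group is reserved for stage $n+1$.

We define maps $u_n$ and $U_n$ below, and set
$$G_0=\mathrm{id},\qquad G_{n+1}=G_nu_nU_nh_n,\qquad f_n=G_nR_{\alpha_n}G_n^{-1}.$$

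**The map $u_n$.** We arrange that
$$u_ne_{n,t_{n,j}}=e_{n,t_{n,j}}A_{n,j}\qquad(|j|\le2K_n).\tag{5.3}$$
For $n=0$, take (5.3) as the definition and extend by the identity.

For $n\ge1$, put $\iota=h_{n-1}^{-1}e_{n-1,0}$. By (H2),
$$R_{\alpha_n}^t\iota=h_{n-1}^{-1}e_{n-1,t}\qquad(|t|\le t_{n-1,K_{n-1}}).\tag{5.4}$$
The images of these embeddings are at mutual distance at least $e^{-a_n}$. By (H1), the sets $g_n^t\iota(S)$ are also disjoint for these $t$.

By (H3), $e_{n,t_{n,j}}=\iota\rho_j$. Apply Proposition 3.3 to the maps $A_{n,j}$, with
$$a=a_{n-1},\qquad K=2K_n,\qquad N=(a_n'')^C.$$
Its hypotheses follow from (H3) and (3.1). The resulting word has at most $a_{n+1}/2=K_{n-1}/2$ factors. After padding, it takes the form
$$F=F_1\cdots F_{K_{n-1}},\qquad F_j=A_{n-1,j}^{-1}\hat P_jA_{n-1,j},$$
with each $\hat P_j$ $a_{n-1}$-small.

Let $u_n$ be obtained by inserting $F$ along $(g_n,\iota)$ with step $t_{n-1,1}$. Then (5.3) holds, and the support of $u_n$ has area $O(\gamma_n)$. Write $u_ng_nu_n^{-1}=\Pi g_n$.

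**The map $U_n$.** Apply Lemma 2.2 to $g_n$, $e_{n,0}$ and $I_n$. By (H2), the embeddings of the tower are the $e_{n,t}$. For $1\le i\le4a_n''$ take
$$\sigma_{t_{n,K_n+i}}=A_i^{-1}P_iA_i,\qquad\sigma_{q_n-t_{n,K_n+i}}=A_i^{-1}P_i^{-1}A_i,$$
with all other $\sigma_t$ trivial. Call the resulting conjugacy $U_n$, and write $U_ng_nU_n^{-1}=\Pi'g_n$. Then
$$U_ne_{n,t}=\begin{cases}e_{n,t},&|t|\le t_{n,K_n},\\e_{n,t}W_n,&t_{n,2K_n}\le t<q_n-t_{n,2K_n}.\end{cases}\tag{5.5}$$

By (S1), both $u_n$ and $U_n$ have size at most $(a_n'')^C$. Hence, by induction,
$$s(G_n)\le a_n.\tag{5.6}$$

**Convergence.** Let $n\ge1$, and put $\theta_t=G_ng_n^tR_{\alpha_n}^{-t}G_n^{-1}$. For $|t|\le q_n$ this map has size at most $a_n^C$, and by (H1) it is $\sqrt{a_n'}$-small. The definitions give
$$f_{n+1}f_n^{-1}=\big(G_nu_n\Pi'u_n^{-1}G_n^{-1}\big)\,\big(G_n\Pi G_n^{-1}\big)\,\theta_1.$$

Consider the first factor. By (5.3) and (2.2), it is a disjointly supported product of maps
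$$(G_ne_{n,t})P_i^{\pm1}(G_ne_{n,t})^{-1}.$$
It is therefore $a_n''$-small.

For the second factor, take $t=t_{n-1,j}$ with $|j|\le K_{n-1}$. Use (5.4), together with (5.5) and (5.3) at stage $n-1$, to get
$$G_ng_n^t\iota=\theta_tG_nR_{\alpha_n}^t\iota=\theta_t\kappa_tA_{n-1,j},\qquad\kappa_t=G_{n-1}e_{n-1,t}.$$
By (2.2), the second factor is a disjointly supported product of maps
$$\theta_t\big(\kappa_t\hat P_{|j|}^{\pm1}\kappa_t^{-1}\big)\theta_t^{-1}.$$
Since $s(\kappa_t)=O(a_{n-1})$, the middle map is $a_{n-1}$-small. Apply (2.1) to each of the three maps separately.

Altogether,
$$\|f_{n+1}f_n^{-1}-\mathrm{id}\|_{C^k}\le C_ke^{-a_{n-1}}.$$
By Lemma 2.1, $f_n$ converges to a map $f$ that induces a $C^\infty$ pseudo-rotation.

### 5.4 The isomorphism

Put $\Phi_n=G_n\Psi_n$. For $\omega\in B_n'$ and $t_{n,2K_n}\le t<q_n-t_{n,2K_n}$, (H4) and (5.5) give
$$U_nh_n\Psi_{n+1}(T^t\omega)=e_{n,t}W_n\tilde\psi_n(\omega).$$
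For $\omega$ outside the exceptional set of Lemma 5.4, this point and $\Psi_n(T^t\omega)$ both lie in $e_{n,t}(\square_n(\omega))$. The support of $u_n$ has area $O(\gamma_n)$. Consequently,
$$\operatorname{dist}(G_n^{-1}\Phi_{n+1},\Psi_n)\le2^{1-m_n}\quad\text{off measure }O(\gamma_n).\tag{5.7}$$
By (5.6), $\operatorname{dist}(\Phi_{n+1},\Phi_n)\le e^{a_n}2^{1-m_n}$ off the same set.

By Borel–Cantelli, $\Phi_n$ converges almost everywhere to a map $\Phi$. Since $(\Phi_n)_*\mu\to\lambda$, we have $\Phi_*\mu=\lambda$. Since $\Phi_nT=f_n\Phi_n$ off measure $O(\gamma_n)$ and $f_n\to f$ uniformly, we have $\Phi T=f\Phi$.

It remains to show that $\Phi$ is invertible modulo null sets. Summing the bounds from the later stages in (5.7) gives
$$\operatorname{dist}(G_n^{-1}\Phi,\Psi_n)\le2^{2-m_n}\quad\text{off measure }O(\gamma_n).$$
There are at most $e^{a_n}$ boxes of stage $n$. So, off measure $O(\gamma_n)$, the points $G_n^{-1}\Phi(\omega)$ and $\Psi_n(\omega)$ lie in the same non-exceptional $n$-box. By Lemma 5.2(i), that box determines the atom of $\eta_{n-1}$ containing $\omega$.

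Let $n\to\infty$. Every $\xi_k$ is then measurable, modulo null sets, with respect to the pullback under $\Phi$ of the Borel σ-algebra. This pullback is $T$-invariant, so it is the whole σ-algebra. Thus $\Phi$ is an isomorphism, and Theorem B is proved. ∎

## 6. Examples and proof of Theorem A

**Lemma 6.1.** *Let $T$ preserve a Borel probability measure on a separable metric space. Suppose that $\operatorname{Lip}(T^t)\le Ct^C$ for $t\ge1$. Suppose also that, for every small $\delta$, a set of measure $1-\delta$ is covered by $\delta^{-C}$ balls of radius $\delta$. Then $T$ has polylogarithmic entropy growth.*

*Proof.* Fix a point $z$. The distribution function of $\operatorname{dist}(z,\cdot)$ is differentiable at almost every $r$. For such $r$, the set $\{|\operatorname{dist}(z,\cdot)-r|\le\delta\}$ has measure $O(\delta)$. Let $\xi$ consist of the ball $B(z,r)$ and its complement. Countably many such partitions generate the σ-algebra.

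Partition a set of measure at least $1-1/t$ into $t^{O(1)}$ pieces whose first $t$ iterates have diameter at most $t^{-2}$. Off measure $O(1/t)$, the piece containing a point determines its $\xi$-name of length $t$. Hence
$$H(\xi^t)\le O(\log t)+O(1/t)\cdot t\log2=O(\log t).\qquad∎$$

The lemma applies to circle rotations. It therefore covers every ergodic system with pure point spectrum, since such a system is generated by countably many eigenfunctions. Systems generated by partitions with polynomially many names satisfy the hypothesis directly. These include interval exchanges, primitive substitutions and Chacon's map.

**Proof of Theorem A.** Let $T$ be the time-one map of the horocycle flow of a compact hyperbolic surface. It has countable Lebesgue spectrum [Pa] and is mixing of all orders [Ma]. Since $\operatorname{Lip}(T^t)=O(t^2)$, Lemma 6.1 applies. By Theorem B, $T$ is isomorphic to a $C^\infty$ pseudo-rotation. ∎

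## References

[AFLXZ] A. Avila, B. Fayad, P. Le Calvez, D. Xu, Z. Zhang, *On mixing diffeomorphisms of the disc*, Invent. Math. 220 (2020), 673–714; arXiv:1509.06906.

[AK] D. Anosov, A. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970), 1–35.

[BCL] F. Béguin, S. Crovisier, F. Le Roux, *Construction of curious minimal uniquely ergodic homeomorphisms on manifolds: the Denjoy–Rees technique*, Ann. Sci. Éc. Norm. Supér. 40 (2007).

[Ben] V. Beneš, *Mathematical Theory of Connecting Networks and Telephone Traffic*, Academic Press, 1965.

[Ber] P. Berger, *Analytic pseudo-rotations*, I and II, arXiv:2210.03438 and arXiv:2402.15303.

[Br] B. Bramham, *Pseudo-rotations with sufficiently Liouvillean rotation number are $C^0$-rigid*, Invent. Math. 199 (2015), 561–580.

[FK] B. Fayad, A. Katok, *Constructions in elliptic dynamics*, Ergodic Theory Dynam. Systems 24 (2004), 1477–1520.

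[FKr1] B. Fayad, R. Krikorian, *Herman's last geometric theorem*, Ann. Sci. Éc. Norm. Supér. 42 (2009), 193–219.

[FKr2] B. Fayad, R. Krikorian, *Some questions around quasi-periodic dynamics*, Proc. ICM 2018, Vol. III, 1909–1932; arXiv:1809.10375.

[FS] B. Fayad, M. Saprykina, *Weak mixing disc and annulus diffeomorphisms with arbitrary Liouville rotation number on the boundary*, Ann. Sci. Éc. Norm. Supér. 38 (2005).

[FSW] B. Fayad, M. Saprykina, A. Windsor, *Non-standard smooth realizations of Liouville rotations*, Ergodic Theory Dynam. Systems 27 (2007).

[FW] M. Foreman, B. Weiss, *A symbolic representation of Anosov–Katok systems*, arXiv:1508.00627.

[He] M. Herman, *Some open problems in dynamical systems*, Doc. Math., Extra Vol. ICM 1998, II, 797–808.

[Ho] H. Hopf, *Über die Sehnen ebener Kontinuen und die Schleifen geschlossener Wege*, Comment. Math. Helv. 9 (1936), 303–319.

[Ka1] A. Katok, *Bernoulli diffeomorphisms on surfaces*, Ann. of Math. 110 (1979), 529–547.

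[Ka2] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980), 137–173.

[LWY] Z. Liu, J. Wang, P. Yu, *Non-rigid disk pseudo-rotations in $C^1$ and $C^{1,\beta}$*, arXiv:2610.09986.

[Ma] B. Marcus, *The horocycle flow is mixing of all degrees*, Invent. Math. 46 (1978), 201–209.

[Mo] C. Moore, *Generalized shifts: unpredictability and undecidability in dynamical systems*, Nonlinearity 4 (1991).

[O] OpenAI, *A zero-entropy system without a smooth positive-volume model*, preprint, September 2026, github.com/openai/math.

[Pa] O. Parasyuk, *Flows of horocycles on surfaces of constant negative curvature*, Uspekhi Mat. Nauk 8 (1953).

[Re] M. Rees, *A minimal positive entropy homeomorphism of the 2-torus*, J. London Math. Soc. 23 (1981).

[Tu] D. Turaev, *Polynomial approximations of symplectic dynamics and richness of chaos in non-hyperbolic area-preserving maps*, Nonlinearity 16 (2003).

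[WY] J. Wang, P. Yu, *Rigidity and non-rigidity of disk pseudo-rotations below $C^2$*, arXiv:2611.25362.
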